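\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=2.5cm,vmargin=2.2cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbf A}
\newcommand{\e}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Optimal boundary gradient estimates]{Optimal boundary gradient estimates for quasilinear elliptic equations of $p$-Laplacian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal H\"older exponent, at boundary points, of the gradient of a $p$-harmonic function vanishing on a flat boundary, for $2<p\leq 7$ and in every dimension $n\geq 2$. It is the planar exponent $\alpha_p$ of Iwaniec and Manfredi, and the estimate holds at the endpoint. For equations $\dv\A(x,u,\nabla u)=0$ of $p$-Laplacian type we deduce boundary Schauder estimates with every exponent below $\alpha_p$. The results follow from a sharp inequality of Alt--Caffarelli--Friedman type for two $p$-subharmonic functions with disjoint supports in a half-ball. This inequality is proved by an explicit maximum principle in two points.
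\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the boundary behavior of the gradient of weak solutions to
\begin{equation}\label{GE}
\dv \A(x,u,\nabla u)=0\quad\text{in}\quad B_1^+,\qquad u=\varphi\quad\text{on}\quad T_1 .
\end{equation}
Here $n\geq2$, $H=\{x\in\R^n: x_n>0\}$, $B_r^+=B_r\cap H$ and $T_r=B_r\cap\partial H$. The vector field is
\begin{equation}\label{structure-1}
\A(x,z,\xi)=\langle G(x,z)\xi,\xi\rangle^{\frac{p-2}{2}}\,G(x,z)\xi,\qquad p>2,
\end{equation}
where $G$ is a symmetric matrix and, for some $\Lambda\geq1$ and $0<\sigma<1$,
\begin{equation}\label{structure-2}
\Lambda^{-1}I\leq G\leq\Lambda I,\qquad |G(x,z)-G(x',z')|\leq\Lambda\,(|x-x'|+|z-z'|)^\sigma .
\end{equation}
This class is preserved when a $C^{1,\sigma}$ boundary is flattened. The model case $G=I$ is the $p$-Laplace equation $\Delta_pu=0$.

Solutions have H\"older continuous gradients. In the interior this is due to Ural'tseva \cite{Ur}, DiBenedetto \cite{D} and Tolksdorf \cite{T}, and at the boundary to Lieberman \cite{Li}. These works give a small, unspecified exponent. The perturbation method of Caffarelli and Peral \cite{CP}, which Nguyen and Phan \cite{NP} extended to vector fields depending on $u$, transfers estimates from a homogeneous reference equation to nearby equations. For the $W^{1,q}$-estimates of \cite{NP}, a Lipschitz bound for the reference equation is enough. In the H\"older scale, what can be transferred is limited by the exact regularity of $p$-harmonic functions, and one needs to know what that regularity is.

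In the plane the answer was found by Iwaniec and Manfredi \cite{IM}. For $p>2$ the optimal H\"older exponent of the gradient is
\begin{equation}\label{alpha}
\alpha_p=\frac{p+\sqrt{p^2+12p-12}}{6(p-1)} .
\end{equation}
Uniform planar estimates with every smaller exponent are in \cite{STU}. The argument of \cite{IM} uses the hodograph transform and does not extend to $n\geq3$. There, Lee and Oh \cite{LO} recently proved the $C^{p'}$-conjecture by reaching the exponent $(1+c_0\min\{p-2,1\})/(p-1)$, with a constant $c_0\in(0,1)$ that is not explicit. Related results in dimensions three and four are due to Behn, Diening and Nowak \cite{BDN} and to Lee \cite{Lee}. The optimal exponent has been studied for $p$ close to $2$, where its first order asymptotics were found in \cite{LL} and the value $\alpha_p$ was obtained in \cite{Near}, and under axial symmetry \cite{Ax}. By odd reflection, interior results also apply on a flat boundary with zero data.

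We show that at such boundary points the planar exponent is the optimal one in every dimension, on a range of $p$ that is far from perturbative.

\begin{theorem}\label{thm:simplest}
Let $n\geq2$ and $2<p\leq7$. Let $u\in W^{1,p}(B_1^+)$ be a bounded weak solution of $\Delta_pu=0$ in $B_1^+$ with $u=0$ on $T_1$. Then
\begin{equation}\label{main-estimate}
|\nabla u(x)-\nabla u(x_0)|\leq C(n,p)\,\|u\|_{L^\infty(B_1^+)}\,|x-x_0|^{\alpha_p}
\qquad\forall x_0\in T_{1/2},\ \forall x\in \overline{B_{1/2}^+}.
\end{equation}
In particular $\partial_nu\in C^{0,\alpha_p}(T_{1/2})$. In no dimension can $\alpha_p$ be replaced by a larger exponent, even in the last statement.
\end{theorem}

For $p=3,4,7$ the exponent $\alpha_p$ equals $0.728\ldots$, $0.622\ldots$ and $1/2$, while $1/(p-1)$ equals $1/2$, $1/3$ and $1/6$. To our knowledge, this is the first sharp gradient exponent in dimensions $n\geq3$ for $p$ away from $2$ that does not come from a symmetry reducing the equation to two variables. Theorem~\ref{thm:quasilinear} extends the estimate to \eqref{GE} for every $\sigma<\alpha_p$.

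Two parts of the problem are not solved here. We do not treat interior critical points, except those lying on a hyperplane about which $u$ is odd. Accordingly, one of the two points in \eqref{main-estimate} has to be on the boundary. We also do not know whether Theorem~\ref{thm:simplest} holds for $p>7$. The bound $p\leq7$ is essential only in the elementary Lemma~\ref{lm:numerical}.

The proof starts from Hopf's lemma: the gradient can degenerate at a boundary point only if $u$ changes sign at all small scales. It is therefore enough to show that $u^+$ and $u^-$ together decay at a definite rate. For $p=2$, such statements come from the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF} and the inequality of Friedland and Hayman \cite{FH}. We instead bound $\sqrt{u^+(x)u^-(y)}$ pointwise by
\begin{equation}\label{barrier}
U\Big(\frac{|x-y|}{2},\sqrt{x_ny_n}\Big),
\end{equation}
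where $U$ is the positive homogeneous $p$-harmonic function in a planar quadrant. The main step, Proposition~\ref{pro:two-point}, shows that \eqref{barrier} is a supersolution for the doubled problem. Equality holds there exactly when $x_n=y_n$, and directions orthogonal to $x-y$ and $e_n$ contribute nothing. For these two reasons the exponent is sharp and independent of $n$.

Several ideas are borrowed. The doubling of variables is that of Ishii and Lions \cite{IL}, and the variations we use are a form of the reflection coupling \cite{LR}, applied to the $p$-Laplacian in \cite{LPS}. Andrews and Clutterbuck \cite{AC} obtained sharp estimates by comparing a function of two points with a lower dimensional model. Maximum principles for geometric means were used for the $p$-Laplacian in \cite{LO} and \cite{Lee}. Our contribution is the function \eqref{barrier} and the exact computation of its second variation, which needs no computer assistance.

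\section{The planar solution and main results}\label{sec:main}

From now on $2<p\leq7$, and $C\geq1$ denotes a constant depending only on $n$ and $p$ unless stated otherwise. We set
\[
q=p-1,\quad \e=p-2,\quad \lambda=\sqrt q-1,\quad \alpha=\alpha_p,\quad k=1+\alpha,\quad \beta=1-\alpha,\quad \gamma=\beta(1+3\alpha).
\]
By \eqref{alpha},
\begin{equation}\label{relation}
q\,\alpha(3\alpha-1)=1+\alpha,\qquad\text{or equivalently}\qquad \e k=q\gamma .
\end{equation}
The function $(1+\alpha)/(\alpha(3\alpha-1))$ decreases for $\alpha>1/3$, so our range of $p$ corresponds to $1/2\leq\alpha<1$.

\subsection{The homogeneous solution in a quadrant}\label{sub:planar}
For $0<s<1$ let
\[
P=1-\beta s,\quad Q=\alpha+\beta s,\quad \tau=s(1-s),\quad J=\alpha-\gamma\tau,\quad Z=\frac{(1-s)Q^2}{sP^2}.
\]
Then $P,Q\in[\frac12,1]$ and
\begin{equation}\label{PQ}
P+Q=k,\qquad PQ=\alpha+\beta^2\tau=J+2\beta k\tau,\qquad J\geq \frac{k(3\alpha-1)}{4}>0 .
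\end{equation}
Since $-\frac12(\log Z)'=\frac1{2\tau}-\frac{\beta k}{PQ}=\frac{J}{2\tau PQ}$, the map $s\mapsto Z$ is a diffeomorphism of $(0,1)$ onto $(0,\infty)$. Hence the formulas
\[
a=r\sqrt s\,P,\qquad b=r\sqrt{1-s}\,Q,\qquad U=r^k\sqrt{\tau}\qquad(r>0)
\]
define a smooth function $U(a,b)$ on $(0,\infty)^2$, homogeneous of degree $k$. We have $Z=b^2/a^2$, and differentiation gives
\begin{equation}\label{dU}
d\log U=P\,d\log a+Q\,d\log b,\qquad dQ=-dP=N\,d\log\frac ab,\qquad N:=\frac{2\beta\tau PQ}{J}.
\end{equation}
Note that $0<N\leq C$. As $U=r^{\alpha-1}ab/(PQ)$ and $r$ is comparable to $a+b$,
\begin{equation}\label{size}
C^{-1}ab\,(a+b)^{\alpha-1}\leq U(a,b)\leq C\,ab\,(a+b)^{\alpha-1}.
\end{equation}

The function $U$ is the classical $p$-harmonic function in a quadrant \cite{K,Ar}; Remark~\ref{rm:equation} below also verifies the equation. Its gradient $\nabla U=r^\alpha(\sqrt{1-s},\sqrt s)$ is continuous on the closed quadrant and normal to both axes. Therefore
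\begin{equation}\label{example}
u_*(x)=\operatorname{sgn}(x_1)\,U(|x_1|,x_n)
\end{equation}
is $p$-harmonic in $H$ and vanishes on $\partial H$. On $\partial H$ we have $\partial_nu_*=\operatorname{sgn}(x_1)(|x_1|/\alpha)^\alpha$. This proves the sharpness claimed in Theorem~\ref{thm:simplest}.

\subsection{Main results}
We call $v$ \emph{$p$-subharmonic} in an open set if $v$ is continuous, $v\in W^{1,p}_{loc}$, and $\Delta_pv\geq0$ in the weak sense. We write $\bar y=(y_1,\dots,y_{n-1},-y_n)$. Theorem~\ref{thm:simplest} will be derived from the following inequality.

\begin{theorem}\label{thm:product}
Let $n\geq2$ and $2<p\leq7$. Let $v_1,v_2\in C(B_1^+\cup T_1)$ be $p$-subharmonic in $B_1^+$ and satisfy
\[
0\leq v_i\leq1,\qquad v_1v_2\equiv0,\qquad v_1=v_2=0\ \text{ on }T_1 .
\]
Then
\begin{equation}\label{product}
v_1(x)\,v_2(y)\leq C(n,p)\,\frac{x_ny_n\,|x-y|^2}{|x-\bar y|^{2-2\alpha_p}}\qquad\forall x,y\in B_{1/2}^+ .
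\end{equation}
In particular,
\begin{equation}\label{ACF}
\sup_{B_r^+}v_1\cdot\sup_{B_r^+}v_2\leq C(n,p)\,r^{2(1+\alpha_p)}\qquad\forall\, 0<r\leq \tfrac12 .
\end{equation}
\end{theorem}

If $v_1$ and $v_2$ are nontrivial and homogeneous of degrees $k_1$ and $k_2$, then \eqref{ACF} gives $k_1+k_2\geq2(1+\alpha_p)$. Equality holds for $u_*^+$ and $u_*^-$. This is a Friedland--Hayman inequality for the $p$-Laplacian in a half-space: among all pairs of disjoint cones in $H$, two quarter-spaces minimize the sum of the degrees.

Applying Theorem~\ref{thm:simplest} to $u(R\,\cdot)$ and letting $R\to\infty$ gives a Liouville theorem, which is sharp by \eqref{example}.

\begin{corollary}
Let $2<p\leq7$, and let $u\in C(\overline H)$ be $p$-harmonic in $H$ and vanish on $\partial H$. If $\liminf_{R\to\infty}R^{-1-\alpha_p}\sup_{B_R^+}|u|=0$, then $u$ is a multiple of $x_n$.
\end{corollary}

For the general equation we have the following boundary Schauder estimate.

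\begin{theorem}\label{thm:quasilinear}
Let $n\geq2$, $2<p\leq7$, $0<\sigma<\alpha_p$ and $M_0>0$. Assume that $\A$ satisfies \eqref{structure-1}--\eqref{structure-2} for $x\in B_1^+$ and $|z|\leq M_0$. If $u\in W^{1,p}(B_1^+)$ is a weak solution of \eqref{GE} with $\|u\|_{L^\infty(B_1^+)}+\|\varphi\|_{C^{1,\sigma}(T_1)}\leq M_0$, then
\[
|\nabla u(x)-\nabla u(x_0)|\leq C(n,p,\sigma,\Lambda,M_0)\,|x-x_0|^{\sigma}\qquad\forall x_0\in T_{1/2},\ \forall x\in\overline{B_{1/2}^+}.
\]
\end{theorem}

By flattening the boundary, the same holds in $C^{1,\sigma}$ domains. The statement is false for $\sigma>\alpha_p$, again by \eqref{example}.

\section{Some algebraic estimates}

The second variation computed in Section~\ref{sec:two-point} involves the following functions of $s\in(0,1)$. Let
\[
S=P^2Z+Q^2=\frac{Q^2}{s},\qquad \chi=1-\frac{2kQ}{S},
\]
and
\begin{align*}
A_0&=q\big[PZ+Q-S+N(1+Z)\big],\qquad\qquad B_0=\frac{\e kZ\,(PQ+kN)}{S},\\
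A_1&=q\Big[2PQ+\frac{2Q(1-Q)}{Z}+\frac{N(1+Z)}{Z}\Big],\\
B_1&=\frac{2k^2PQZ\,(\e P+\lambda^2Q)}{S^2}+Nk^2\Big[\frac{\e}{S}+\frac{\lambda^2Q^2(1+Z)}{S^2}\Big].
\end{align*}
Clearly $A_1$, $B_0$ and $B_1$ are positive. We also introduce
\[
\xi=\frac{(1+3\alpha)s}{\alpha}-1,\qquad j=\frac J\alpha=1-\beta(1-s)(1+\xi)\in(0,1),\qquad \theta=\frac{\lambda^2}{\e}=\frac{\sqrt q-1}{\sqrt q+1}.
\]

\begin{lemma}\label{lm:identity}
We have $A_0=B_0$ and
\begin{equation}\label{reduced}
\frac{Qj}{2q\alpha^2(1-j)}\,\big(A_1+\chi^2B_0-B_1\big)
=\frac{j(j+\beta s\xi)}{1-j}+\frac{Q\xi^2}{2s}-\theta k\Big(1+\frac{\beta s\xi}{P}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Put $W=sP^2+(1-s)Q^2$. Expanding gives $W=\alpha^2+\gamma\tau=\alpha k-J$. From the definitions, \eqref{relation} and \eqref{PQ},
\[
1+Z=\frac{W}{sP^2},\qquad \frac ZS=\frac{1-s}{P^2},\qquad PQ+kN=\frac{P^2Q^2}{J},\qquad qW-\e k^2\tau=q\alpha J .
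\]
Thus $B_0=q\gamma(1-s)Q^2/J$. Since $k(PZ+Q)=S+PQ(1+Z)$ and $W-\alpha J=k\gamma\tau$,
\[
A_0=\frac qk\big[(1+Z)(PQ+kN)-\alpha S\big]=\frac{qQ^2}{ksJ}\,(W-\alpha J)=B_0 .
\]

The same substitutions give
\begin{align*}
A_1&=2q\Big[PQ+\frac{\beta sP^2}{Q}\Big]+\frac{qNW}{(1-s)Q^2},\\
B_1&=2k^2\tau\Big[\frac{\e}{Q}+\frac{\lambda^2}{P}\Big]+\frac{\e k^2\tau N}{(1-s)Q^2}+\frac{\lambda^2k^2sWN}{P^2Q^2}.
\end{align*}
We subtract, use $qW-\e k^2\tau=q\alpha J$, and insert the value of $N$. The result is
\[
\frac Q2(A_1-B_1)=qP\big[Q^2+\beta s(P+\alpha)\big]-\e k^2\tau-\frac{\lambda^2k^2\tau}{PJ}\,(QJ+\beta sW).
\]
Now $Q^2+\beta s(P+\alpha)=\alpha^2+\gamma s$ and $\e k^2=qk\gamma$. So the first two terms on the right add up to
\[
q\alpha\,(J+\gamma s^2-\alpha\beta s)=q\alpha^2(j+\beta s\xi).
\]
In the third term we have $QJ+\beta sW=\alpha(J+\beta ks)=\alpha^2(P+\beta s\xi)$ and $\lambda^2k^2\tau=\theta qk\alpha(1-j)$. Hence
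\[
\frac Q2(A_1-B_1)=q\alpha^2\Big[j+\beta s\xi-\theta k\,\frac{1-j}{j}\Big(1+\frac{\beta s\xi}{P}\Big)\Big].
\]
Finally, $\chi=1-2ks/Q=-\alpha\xi/Q$ and $\gamma\tau=\alpha(1-j)$, so that
\[
\frac Q2\chi^2B_0=q\alpha^2\,\frac{1-j}{j}\cdot\frac{Q\xi^2}{2s}.
\]
Adding the last two identities gives \eqref{reduced}.
\end{proof}

\begin{lemma}\label{lm:numerical}
If $2<p\leq7$, then $B_1<A_1+\chi^2B_0$ for every $s\in(0,1)$.
\end{lemma}

\begin{proof}
Recall that $1/2\leq\alpha<1$. Since $(2\alpha-1)(3-\alpha)\geq0$, we get from \eqref{relation} that $1/q\geq\frac23\alpha^2$. Hence $q^{-1/2}\geq0.81\,\alpha$ and
\[
\theta k\leq\frac{(1+\alpha)(1-0.81\alpha)}{1+0.81\alpha}<0.64,
\]
because the middle expression decreases on $[\frac12,1]$ and equals $0.635\ldots$ at $\alpha=\frac12$.

Next, $\alpha/(1+3\alpha)\geq1/5$, $\alpha\beta/(1+3\alpha)\leq1/10$ and $\beta\leq1/2$. It follows that $-1<\xi<4$ and
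\begin{equation}\label{crude}
s\geq\frac{1+\xi}{5},\qquad \beta s\leq\frac{1+\xi}{10},\qquad j\geq1-\frac{(1+\xi)(4-\xi)}{10}=\frac{6-3\xi+\xi^2}{10}.
\end{equation}
Let $\Gamma$ be the sum of the first two terms on the right of \eqref{reduced}. We must show that $\Gamma>\theta k(1+\beta s\xi/P)$.

If $\xi\leq0$, then $j\geq3/5$ and $\beta s\xi\geq-1/40$ by \eqref{crude}. Thus
\[
\Gamma\geq\frac32\cdot\frac{23}{40}>0.64>\theta k\Big(1+\frac{\beta s\xi}{P}\Big).
\]

Let now $0<\xi<4$. From $(2j-1)^2\geq0$ and \eqref{crude},
\[
\frac{j^2}{1-j}\geq3j-1\geq\frac{8-9\xi+3\xi^2}{10}.
\]
From \eqref{crude} and $4\xi^2-7\xi+4>0$,
\[
\frac{j\beta s}{1-j}=\frac{js}{(1-s)(1+\xi)}\geq\frac{j}{4-\xi}\geq\frac18 .
\]
Moreover, $\frac{Q}{2s}=\frac{1+3\alpha}{2(1+\xi)}+\frac\beta2\geq\frac{1+\alpha}{1+\xi}$. Together with $(3\xi-1)^2\geq0$, this gives
\[
\frac{Q\xi^2}{2s}\geq\frac32\cdot\frac{\xi^2}{1+\xi}\geq\frac{3(7\xi-1)}{32}.
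\]
Summing up, $\Gamma\geq0.70625-0.11875\,\xi+0.3\,\xi^2$. On the other side, \eqref{crude} yields
\[
\frac{\beta s}{P}\leq\frac{1+\xi}{9-\xi}\leq\frac{1+2\xi}{9}.
\]
Consequently,
\[
\Gamma-0.64\Big(1+\frac{\beta s\xi}{P}\Big)\geq0.066-0.19\,\xi+0.157\,\xi^2 .
\]
This quadratic is positive, since $0.19^2<4\cdot0.066\cdot0.157$.
\end{proof}

\section{A differential inequality in two points}\label{sec:two-point}

For distinct $x,y\in H$ let
\[
a=\frac{|x-y|}{2},\qquad b=\sqrt{x_ny_n},\qquad L(x,y)=\log U(a,b),\qquad \be=\frac{x-y}{|x-y|},\qquad R=I-2\be\otimes\be .
\]
The quantities $P,Q,Z,\dots$ are evaluated at the value of $s$ for which $Z=b^2/a^2$. For a function $\Phi(x,y)$ we denote the partial gradients by $\Phi_x,\Phi_y$, and we write $|D\Phi|^2=|\Phi_x|^2+|\Phi_y|^2$. For a unit vector $\nu$ let
\[
\Sigma_\nu=I+\lambda\,\nu\otimes\nu,\qquad\text{so that}\qquad\Sigma_\nu^2=I+\e\,\nu\otimes\nu,\qquad\Sigma_\nu\nu=\sqrt q\,\nu .
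\]
We say that $\nu$ is \emph{a direction of} $\zeta\in\R^n$ if $\zeta=|\zeta|\nu$. In particular, every unit vector is a direction of $0$. Given unit vectors $\nu_1,\nu_2$, define
\[
\cA[\Phi]=\sum_{i=1}^nD^2\Phi\big[(\Sigma_{\nu_1}e_i,\,\Sigma_{\nu_2}Re_i)\big],\qquad
\cE(x,y,\nu_1,\nu_2)=\cA[L]+2q|DL|^2,
\]
where $M[v]=\langle Mv,v\rangle$. The sum does not depend on the orthonormal basis. Hence $\cE$ is unchanged when $(x,\nu_1)$ and $(y,\nu_2)$ are interchanged. It is also invariant under horizontal translations, and homogeneous of degree $-2$ in $(x,y)$.

\subsection{The exact inequality}

\begin{proposition}\label{pro:two-point}
Let $\nu_1$ and $\nu_2$ be directions of $L_x$ and $L_y$. Then $\cE\leq0$, and $\cE<0$ if $x_n\neq y_n$.
\end{proposition}

\begin{proof}
We may assume that $x_n\geq y_n$ and $x_ny_n=1$, so that $Z=a^{-2}$. Write
\[
e_n=t\be+c\bff,\qquad t,c\geq0,\qquad t^2+c^2=1,
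\]
with a unit vector $\bff\perp\be$. With $\mu=(x_n+y_n)/2$ we have
\[
x_n=\mu+\frac{t}{\sqrt Z},\qquad y_n=\mu-\frac{t}{\sqrt Z},\qquad \mu^2=1+\frac{t^2}{Z},\qquad\frac12\Big(\frac1{x_n^2}+\frac1{y_n^2}\Big)=1+\frac{2t^2}{Z}.
\]

\smallskip\noindent\textbf{Step 1: the two directions.} By \eqref{dU},
\begin{equation}\label{gradients}
2L_x=\frac Pa\,\be+\frac{Q}{x_n}\,e_n,\qquad 2L_y=-\frac Pa\,\be+\frac{Q}{y_n}\,e_n .
\end{equation}
It follows that
\begin{equation}\label{term-0}
2|DL|^2=S+\frac{2Q^2t^2}{Z}-2PQt^2 .
\end{equation}
Let $m=P\mu\sqrt Z$, so that $m^2=P^2(Z+t^2)$. Then
\[
g_1:=2x_nL_x=(m+kt)\be+Qc\,\bff,\qquad g_2:=2y_nRL_y=(m-kt)\be+Qc\,\bff .
\]
Therefore $|g_{1,2}|^2=S+2kPt^2\pm2kmt$, and
\[
|g_1|^2|g_2|^2=S^2+4kPQ(Q-PZ)t^2=S^2(c^2+\chi^2t^2).
\]
The vector $g_1$ never vanishes, and $g_2=0$ exactly when $c=\chi=0$. In that case $\bff$ is arbitrary, and we choose it so that $R\nu_2$ lies in the span of $\be$ and $\bff$. In all cases we can write
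\[
n_1:=\nu_1=\cos\phi_1\,\be+\sin\phi_1\,\bff,\qquad n_2:=R\nu_2=\cos\phi_2\,\be+\sin\phi_2\,\bff .
\]
Put
\[
X=\tfrac12(\sin^2\phi_1+\sin^2\phi_2),\quad Y=\tfrac12(\sin\phi_1\cos\phi_1+\sin\phi_2\cos\phi_2),\quad\Delta=\sin^2(\phi_1-\phi_2).
\]
We claim that there is a number $\omega$ with
\begin{equation}\label{omega}
0\leq\omega\leq\frac1{1+\chi^2t^2}
\end{equation}
such that
\begin{equation}\label{angles}
X=\omega\,\frac{Q^2(S+2kPt^2)}{S^2},\qquad\Delta=\omega\,\frac{4k^2Q^2t^2}{S^2},\qquad\mu\sqrt Z\,X+cY=\omega\,\frac{\mu\sqrt Z\,kQ}{S}.
\end{equation}
If $g_2\neq0$, take $\omega=c^2/(c^2+\chi^2t^2)$. The first two identities are read off from $n_i=g_i/|g_i|$, and the third follows from the first and
\[
Y=\frac{Qcm\,(S-2kQt^2)}{|g_1|^2|g_2|^2}.
\]
If $g_2=0$, then $t=1$, $S=2kQ$ and $\phi_1=0$, and \eqref{angles} holds with $\omega=\sin^2\phi_2$. This proves the claim.

We also record that
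\begin{equation}\label{horizontal}
\frac{1-\langle\nu_1,e_n\rangle^2}{x_n^2}=\frac{P^2Z}{Q^2}\sin^2\phi_1,\qquad\frac{1-\langle\nu_2,e_n\rangle^2}{y_n^2}=\frac{P^2Z}{Q^2}\sin^2\phi_2 .
\end{equation}
Indeed, the horizontal part of $2L_x$ has length $Pc\sqrt Z$, while its $\bff$-component is $Qc/x_n$. The same argument applies to $L_y$ if $L_y\neq0$. If $L_y=0$, then $\be=e_n$ and $P\sqrt Z=Q/y_n$, and the second identity holds again.

\smallskip\noindent\textbf{Step 2: the second variation.} By \eqref{dU},
\begin{equation}\label{hessian}
D^2L=P\,D^2\log a+Q\,D^2\log b-N\,D\log\frac ab\otimes D\log\frac ab .
\end{equation}
For $v,w\in\R^n$ we have
\[
D^2\log a\,[(v,w)]=\frac Z4\,R[v-w],\qquad D^2\log b\,[(v,w)]=-\frac12\Big(\frac{v_n^2}{x_n^2}+\frac{w_n^2}{y_n^2}\Big).
\]
Write $\Sigma_i=\Sigma_{n_i}$, so that $\Sigma_{\nu_2}R=R\Sigma_2$. Then
\begin{align*}
\sum_{i=1}^nR[\Sigma_1e_i-R\Sigma_2e_i]&=\tr(R\Sigma_1^2)+\tr(R\Sigma_2^2)-2\tr(\Sigma_1\Sigma_2)\\
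&=\tr\big((\Sigma_1-\Sigma_2)^2\big)-2|\Sigma_1\be|^2-2|\Sigma_2\be|^2=2\lambda^2\Delta-4(q-\e X).
\end{align*}
Using this, \eqref{horizontal} and $|\Sigma_\nu e_n|^2=q-\e(1-\langle\nu,e_n\rangle^2)$, we find
\begin{equation}\label{term-1}
\cA[\log a]=Z\Big(\frac{\lambda^2\Delta}{2}-q+\e X\Big),\qquad\cA[\log b]=-q\Big(1+\frac{2t^2}{Z}\Big)+\frac{\e P^2Z}{Q^2}\,X .
\end{equation}

The last term in \eqref{hessian} contributes $-NV$ to $\cA[L]$, where
\[
V=|\Sigma_1h_1+\Sigma_2h_2|^2,\qquad h_1=\nabla_x\log\frac ab,\qquad h_2=R\nabla_y\log\frac ab .
\]
By \eqref{dU}, $Qh_1=\frac k2\sqrt Z\,\be-L_x$ and $Qh_2=\frac k2\sqrt Z\,\be-RL_y$. Moreover, $\Sigma_1L_x=\sqrt q\,L_x$, $\Sigma_2RL_y=\sqrt q\,RL_y$, and
\[
\Sigma_i\be=\sqrt q\,\be-\lambda w_i,\qquad w_i=\sin^2\phi_i\,\be-\sin\phi_i\cos\phi_i\,\bff .
\]
Hence
\[
\Sigma_1h_1+\Sigma_2h_2=\sqrt q\,(h_1+h_2)-\frac{\lambda k\sqrt Z}{Q}\,(X\be-Y\bff).
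\]
A direct computation gives $h_1+h_2=\mu(\mu\sqrt Z\,\be-c\bff)$, whose squared length is $\mu^2(1+Z)$. Since $|w_i|^2=\sin^2\phi_i$ and $|w_1-w_2|^2=\Delta$, the parallelogram law and \eqref{angles} give
\[
X^2+Y^2=X-\frac\Delta4=\frac{\omega Q^2}{S^2}\big[S+(P^2-Q^2)t^2\big]=\frac{\omega Q^2}{S^2}\Big[S\mu^2-\frac{Q^2(1+Z)}{Z}\,t^2\Big].
\]
We expand the square, using the third identity in \eqref{angles} and $2\lambda\sqrt q-\lambda^2=\e$. This yields
\begin{equation}\label{term-2}
V=q\mu^2(1+Z)-\omega k^2\Big[\frac{\e\mu^2Z}{S}+\frac{\lambda^2Q^2(1+Z)}{S^2}\,t^2\Big].
\end{equation}

\smallskip\noindent\textbf{Step 3: conclusion.} By \eqref{term-0}, \eqref{hessian} and \eqref{term-1},
\[
\cE=q(S-PZ-Q)-2qt^2\Big[PQ+\frac{Q(1-Q)}{Z}\Big]+\frac{\e kPZ}{Q}\,X+\frac{\lambda^2PZ}{2}\,\Delta-NV .
\]
Inserting \eqref{angles}, \eqref{term-2} and $\mu^2=1+t^2/Z$, we arrive at
\begin{equation}\label{exact}
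\cE=-A_0-A_1t^2+\omega\,(B_0+B_1t^2).
\end{equation}
Since $A_0=B_0$ and $A_1,B_0,B_1>0$, it follows from \eqref{omega} that
\[
\cE\leq-\frac{(A_1+\chi^2B_0-B_1)\,t^2+A_1\chi^2t^4}{1+\chi^2t^2}.
\]
By Lemma~\ref{lm:numerical}, the right side is nonpositive, and it is negative if $t\neq0$.
\end{proof}

\begin{remark}\label{rm:equation}
If $x_n=y_n$, the variations defining $\cA$ keep the two points at equal heights, and $\cE$ is the value of $U^{-1}|\nabla U|^{2-p}\Delta_pU$ at $(a,b)$. In this case $t=0$ and $\omega=1$ in \eqref{exact}. Thus the identity $A_0=B_0$ says that $U$ is $p$-harmonic.
\end{remark}

\subsection{Stability of the inequality}
A cut-off function will perturb the directions $\nu_1$ and $\nu_2$. To measure the effect, let
\[
\Theta_x=\frac1a+\frac1{x_n},\qquad\Theta_y=\frac1a+\frac1{y_n},\qquad\Theta=\max\{\Theta_x,\Theta_y\}.
\]

\begin{lemma}\label{lm:stability}
We have $C^{-1}\Theta\leq|DL|\leq C\Theta$. If $\eta>0$, $|\zeta_1|,|\zeta_2|\leq\eta$, and $\nu_1,\nu_2$ are directions of $L_x+\zeta_1$ and $L_y+\zeta_2$, then
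\[
\cE(x,y,\nu_1,\nu_2)\leq C\eta\,\Theta .
\]
\end{lemma}

\begin{proof}
Assume that $x_n\geq y_n$, so that $\Theta=\Theta_y$. Formula \eqref{gradients} does not depend on the normalization $x_ny_n=1$. Since $\langle\be,e_n\rangle\geq0$ and $P,Q\in[\frac12,1]$, it shows that
\begin{equation}\label{lower}
|L_x|\geq\frac{\Theta_x}{C},\qquad\text{and}\qquad|L_y|\geq\frac{\Theta_y}{10}\quad\text{unless}\quad\frac a4\leq y_n\leq4a .
\end{equation}
This gives the lower bound for $|DL|$, and the upper bound is clear. By \eqref{hessian},
\[
|D^2_{xx}L|\leq C\Theta_x^2,\qquad|D^2_{xy}L|\leq C\Theta_x\Theta_y,\qquad|D^2_{yy}L|\leq C\Theta_y^2 .
\]
Hence $|\cE|\leq C\Theta^2$, and
\begin{equation}\label{lipschitz}
|\cE(x,y,\nu_1,\nu_2)-\cE(x,y,\nu_1',\nu_2')|\leq C\Theta\,\big(\Theta_x|\nu_1-\nu_1'|+\Theta_y|\nu_2-\nu_2'|\big).
\end{equation}

Suppose that the last assertion of the lemma fails. Then there is a sequence of configurations along which $\cE/(\eta\Theta)\to+\infty$, and therefore $\eta/\Theta\to0$. By scaling and translation we may take $a=1$ and $y$ on the vertical axis.

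If $|L_y|/\Theta_y$ stays away from zero along a subsequence, we apply \eqref{lipschitz} with $\nu_1'=L_x/|L_x|$ and $\nu_2'=L_y/|L_y|$. Since $|\nu_1-\nu_1'|\leq2\eta/|L_x|$ and $|\nu_2-\nu_2'|\leq2\eta/|L_y|$, Proposition~\ref{pro:two-point} and \eqref{lower} show that $\cE/(\eta\Theta)$ is bounded from above along this subsequence. This is a contradiction.

So $|L_y|/\Theta_y\to0$. By \eqref{lower} we eventually have $\frac14\leq y_n\leq4$, and then $\eta\to0$. A subsequence of the configurations converges to one in which $L_y=0$, $\nu_1=L_x/|L_x|$ and $\cE\geq0$. But $L_y=0$ forces $\be=e_n$, so that $x_n\neq y_n$. This contradicts the strict inequality in Proposition~\ref{pro:two-point}.
\end{proof}

\section{Comparing two subsolutions}

We use the second order superjets $J^{2,+}$ and their closures $\bar J^{2,+}$, as in \cite{CIL}. The next fact is standard; see \cite{JLM}. We give the proof because the case of a vanishing gradient is needed.

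\begin{lemma}\label{lm:viscosity}
Let $v$ be positive and $p$-subharmonic near $x_0$, and let $(\zeta,M)\in\bar J^{2,+}(\log v)(x_0)$. Then some direction $\nu$ of $\zeta$ satisfies $\tr(\Sigma_\nu^2M)+q|\zeta|^2\geq0$.
\end{lemma}

\begin{proof}
The conclusion is preserved under limits, so we may assume that $(\zeta,M)\in J^{2,+}(\log v)(x_0)$. We normalize $v(x_0)=1$. Then $(\zeta,M')\in J^{2,+}v(x_0)$ with $M'=M+\zeta\otimes\zeta$.

Suppose that $\tr(\Sigma_\nu^2M')<0$ for every direction $\nu$ of $\zeta$. For small $\delta>0$, the polynomial
\[
\phi(x)=1+\langle\zeta,x-x_0\rangle+\tfrac12(M'+\delta I)[x-x_0]
\]
then satisfies $\Delta_p\phi\leq0$ near $x_0$, classically and hence weakly. On small spheres centered at $x_0$ we have $v<\phi$. The comparison principle gives $v(x_0)<\phi(x_0)$, which is false.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:product}}]
For distinct $x,y\in B_{3/4}^+$ and $K\geq1$ define
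\[
\Psi=e^F,\qquad F(x,y)=\log K+h(L(x,y))+\psi(x)+\psi(y),
\]
where
\[
h(L)=L-\log(1+e^{L/8}),\qquad\psi(x)=-4\log\Big(\frac9{16}-|x|^2\Big)>0 .
\]
We claim that $\sqrt{v_1(x)v_2(y)}\leq\Psi(x,y)$ if $K=K(n,p)$ is large. This implies \eqref{product}, by \eqref{size} and the identity $4(a^2+b^2)=|x-\bar y|^2$. Estimate \eqref{ACF} follows from \eqref{product}.

Suppose that $m_0:=\sup\big(\sqrt{v_1(x)v_2(y)}-\Psi\big)>0$. On the set where this difference exceeds $m_0/2$ we have $v_1(x),v_2(y)\geq m_0^2/4$. By uniform continuity and the assumptions on $v_1$ and $v_2$, the numbers $x_n$, $y_n$ and $|x-y|$ are bounded away from zero on that set. As $\Psi\leq1$ there, $\psi(x)$ and $\psi(y)$ are bounded as well. Hence the supremum is attained at an interior pair $(x,y)$ with $x\neq y$ and $v_1(x)v_2(y)>0$.

At this pair, $\log v_1(x)+\log v_2(y)-\Phi(x,y)$ has a local maximum, where $\Phi=2\log(\Psi+m_0)$. By the theorem on sums \cite[Theorem~3.2]{CIL}, for each $\delta>0$ there are symmetric matrices $M_1,M_2$ such that
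\[
(\Phi_x,M_1)\in\bar J^{2,+}(\log v_1)(x),\quad(\Phi_y,M_2)\in\bar J^{2,+}(\log v_2)(y),\quad
\begin{pmatrix}M_1&0\\0&M_2\end{pmatrix}\leq D^2\Phi+\delta I .
\]
Let $\nu_1,\nu_2$ be the directions given by Lemma~\ref{lm:viscosity}. We test the matrix inequality with the vectors $(\Sigma_{\nu_1}e_i,\Sigma_{\nu_2}Re_i)$, sum over $i$, and let $\delta\to0$ along a sequence for which the directions converge. This gives directions $\nu_1$ of $\Phi_x$ and $\nu_2$ of $\Phi_y$ such that
\begin{equation}\label{at-max}
\cA[\Phi]+q|D\Phi|^2\geq0 .
\end{equation}
With $\vartheta=\Psi/(\Psi+m_0)\in(0,1)$, we have
\[
D\Phi=2\vartheta\,DF,\qquad D^2\Phi=2\vartheta\,D^2F+2\vartheta(1-\vartheta)\,DF\otimes DF .
\]
In particular $\nu_1,\nu_2$ are directions of $F_x,F_y$, and so
\[
\cA[\Phi]=2\vartheta\,\cA[F]+2\vartheta(1-\vartheta)\,q\,|F_x+RF_y|^2\leq2\vartheta\,\cA[F]+4\vartheta(1-\vartheta)\,q\,|DF|^2 .
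\]
Thus \eqref{at-max} implies
\begin{equation}\label{at-max-F}
\cA[F]+2q|DF|^2\geq0 .
\end{equation}

We now bound the left side of \eqref{at-max-F} from above. Since $a,b\geq1/\Theta$ and $a,b\leq1$, \eqref{size} gives $C^{-1}\Theta^{-2}\leq e^L\leq C$. Consequently
\[
h''(L)<0,\qquad\frac78\leq h'(L)\leq1,\qquad1-h'(L)\geq C^{-1}\Theta^{-1/4}.
\]
From $\Psi\leq1$ we also get $Ke^{\psi(x)+\psi(y)}\leq C\Theta^2$. Since $|\nabla\psi|^2+|D^2\psi|\leq Ce^{\psi/2}$, it follows that
\[
\Theta\geq C^{-1}\sqrt K,\qquad\text{and}\qquad|\nabla\psi|^2+|D^2\psi|\leq C\Theta\quad\text{at $x$ and at $y$}.
\]
The vectors $\nu_1,\nu_2$ are directions of $L_x+\nabla\psi(x)/h'$ and $L_y+\nabla\psi(y)/h'$. Lemma~\ref{lm:stability}, applied with $\eta=C\Theta^{1/2}$, gives $\cE\leq C\Theta^{3/2}$. Therefore
\begin{align*}
\cA[F]+2q|DF|^2&\leq h'\cA[L]+2q(h')^2|DL|^2+C\Theta^{3/2}\\
&=h'\cE-2qh'(1-h')|DL|^2+C\Theta^{3/2}\leq C\Theta^{3/2}-C^{-1}\Theta^{7/4}.
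\end{align*}
For large $K$ the right side is negative, which contradicts \eqref{at-max-F}. This proves the claim.
\end{proof}

\section{Gradient estimates at the boundary}

\subsection{Estimates for $p$-harmonic functions}
A $p$-harmonic function in $B_r^+$ that vanishes on $T_r$ extends by odd reflection to a $p$-harmonic function in $B_r$. We use three classical facts.
\begin{itemize}
\item[(i)] There is $\eta=\eta(n,p)\in(0,1)$ such that $\|u\|_{C^{1,\eta}(B_r)}\leq C(n,p,r)\|u\|_{L^\infty(B_1)}$ for all $r<1$ and all $p$-harmonic $u$ in $B_1$; see \cite{D,T}.
\item[(ii)] On a ball where $|\nabla u|$ is bounded from below, $u$ satisfies interior $C^2$ estimates depending only on $n$, $p$, the radius, the lower bound and $\|u\|_{C^{1,\eta}}$. This follows from difference quotients and linear Schauder theory \cite[Theorem~8.32]{GT}.
\item[(iii)] If $u\geq0$ is $p$-harmonic in $B_r^+$, vanishes on $T_r$ and is not identically zero, then $\partial_nu(0)>0$. This is the strong maximum principle together with Hopf's lemma \cite{V}.
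\end{itemize}

\begin{lemma}\label{lm:one-sign}
There is $\kappa=\kappa(n,p)>0$ with the following property. If $v$ is $p$-harmonic in $B_2^+$, vanishes on $T_2$, and
\[
\sup_{B_2^+}|v|\leq4,\qquad\sup_{B_1^+}|v|\geq1,\qquad\min\Big\{\sup_{B_2^+}v^+,\ \sup_{B_2^+}v^-\Big\}\leq\kappa,
\]
then $|\nabla v(x)-\nabla v(0)|\leq C|x|$ for all $x\in\overline{B_1^+}$.
\end{lemma}

\begin{proof}
If $\kappa$ is small, then $|\nabla v(0)|\geq\kappa$. Otherwise, by (i), a sequence of counterexamples with $\kappa\to0$ would have a subsequence converging in $C^1_{loc}(B_2)$. The limit would be a nontrivial solution of one sign in $B_2^+$ whose gradient vanishes at $0$, contrary to (iii).

By (i), $|\nabla v|\geq\kappa/2$ in a ball $B_\rho$ with $\rho=\rho(n,p)$. The estimate follows from (ii) for $|x|\leq\rho/2$, and from (i) for $|x|\geq\rho/2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:simplest}}]
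Sharpness was shown in Subsection~\ref{sub:planar}. By translation, scaling and (i), it is enough to prove \eqref{main-estimate} for $x_0=0$, $|x|\leq1/4$ and $\|u\|_{L^\infty(B_1^+)}\leq1$. Theorem~\ref{thm:product}, applied to $u^+$ and $u^-$, gives
\begin{equation}\label{decay}
\sup_{B_r^+}u^+\cdot\sup_{B_r^+}u^-\leq C_0\,r^{2k}\qquad\forall\,0<r\leq\tfrac12 .
\end{equation}
Fix $K\geq16$ with $16C_0/K^2\leq\kappa$, and let $M(r)=\sup_{B_r^+}|u|$. If $M(2^{-i})\leq K2^{-ik}$ for all $i\geq0$, then (i) yields $|\nabla u(x)|\leq CK|x|^\alpha$, and we are done.

Otherwise let $r$ be the largest number of the form $2^{-i}$ with $M(r)>Kr^k$. Then $r\leq1/8$. The function $v=u(r\,\cdot)/(Kr^k)$ satisfies
\[
\sup_{B_2^+}|v|\leq2^k\leq4,\qquad\sup_{B_1^+}|v|>1,\qquad\sup_{B_2^+}v^+\cdot\sup_{B_2^+}v^-\leq\frac{16C_0}{K^2}\leq\kappa,
\]
where we used \eqref{decay}. One of the two factors in the last product exceeds $1$, so Lemma~\ref{lm:one-sign} applies. It gives
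\[
|\nabla u(x)-\nabla u(0)|\leq CKr^{\alpha-1}|x|\leq CK|x|^\alpha\qquad\text{for }|x|\leq r .
\]
By the choice of $r$ we also have $M(\rho)\leq4K\rho^k$ for $r\leq\rho\leq1$. Hence (i) gives $|\nabla u(x)|+|\nabla u(0)|\leq CK|x|^\alpha$ for $r\leq|x|\leq1/4$.
\end{proof}

\subsection{Estimates for quasilinear equations}
We use the local form of Lieberman's theorem \cite{Li}. Under \eqref{structure-1}--\eqref{structure-2}, a weak solution of \eqref{GE} with $\|u\|_{L^\infty(B_1^+)}+\|\varphi\|_{C^{1,\sigma}(T_1)}\leq M_0$ satisfies
\begin{equation}\label{Lieberman}
\|u\|_{C^{1,\eta}(\overline{B_{3/4}^+})}\leq C,
\end{equation}
where $\eta\in(0,\sigma]$ and $C$ depend only on $n,p,\sigma,\Lambda,M_0$. In this subsection all constants may depend on these quantities.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:quasilinear}}]
By \eqref{Lieberman}, the matrix $G(x,u(x))$ is bounded in $C^{0,\sigma}(\overline{B_{3/4}^+})$. We may therefore assume that $G$ does not depend on $z$, and we write $\A(x,\xi)$. After a translation, a linear change of variables preserving $H$, and the subtraction of a constant, we may also assume that $x_0=0$, $G(0)=I$ and $u(0)=0$.

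For $0<\delta\leq1/2$, let $\cS_\delta$ be the class of all solutions $v$ in $B_1^+$ of equations of this form such that
\[
G(0)=I,\qquad[G]_{C^{0,\sigma}}\leq\delta,\qquad v(0)=0,\qquad|v|\leq1,\qquad[\nabla'v]_{C^{0,\sigma}(T_1)}\leq\delta .
\]
Here $\nabla'$ is the tangential gradient. Estimate \eqref{Lieberman} holds uniformly in $\cS_\delta$.

\smallskip\noindent\textbf{Step 1.} \emph{There are $\delta$ and $\rho\in(0,\frac14)$ such that, if $v\in\cS_\delta$ and $|\nabla v(0)|\leq\delta$, then $\rho^{-1-\sigma}v(\rho\,\cdot)\in\cS_\delta$.}

Only the bound $\sup_{B_\rho^+}|v|\leq\rho^{1+\sigma}$ needs proof. By \eqref{Lieberman}, every sequence of such functions with $\delta\to0$ has a subsequence converging in $C^1(\overline{B_{3/4}^+})$. The limit $v_\infty$ is $p$-harmonic, vanishes on $T_{3/4}$, and satisfies $|v_\infty|\leq1$ and $\nabla v_\infty(0)=0$. By Theorem~\ref{thm:simplest}, $|v_\infty(x)|\leq C_1|x|^{1+\alpha}$ in $B_{1/4}^+$, with $C_1=C_1(n,p)$. We choose $\rho$ with $C_1\rho^{\alpha-\sigma}\leq1/2$, and then $\delta$ small enough.

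\smallskip\noindent\textbf{Step 2.} \emph{If $v\in\cS_\delta$ and $|\nabla v(0)|>\delta$, then $|\nabla v(x)-\nabla v(0)|\leq C|x|^\sigma$ in $\overline{B_{1/2}^+}$.}

Let $\xi_0=\nabla v(0)$ and $w=v-\langle\xi_0,x\rangle$. By \eqref{Lieberman}, $|\nabla w|\leq|\xi_0|/2$ in a half-ball of fixed radius. In this half-ball,
\[
\dv(\mathbf b\nabla w)=\dv f,\qquad\mathbf b=\int_0^1\partial_\xi\A(x,\xi_0+t\nabla w)\,dt,\qquad f=\A(0,\xi_0)-\A(x,\xi_0).
\]
The matrix $\mathbf b$ is uniformly elliptic and bounded in $C^{0,\eta}$. The functions $f$ and $\nabla'w|_{T_1}$ are bounded in $C^{0,\sigma}$ and vanish at $0$. For $K\geq1$ let
\[
m(r)=\max\Big\{\sup_{B_r^+}|w|,\ Kr^{1+\sigma}\Big\}.
\]
By the linear boundary estimate \cite[Corollary~8.36]{GT}, the functions $w(r\,\cdot)/m(r)$ are bounded in $C^{1,\eta}(\overline{B_{1/2}^+})$ for small $r$. As $r\to0$ and $K\to\infty$, each of their limits solves a uniformly elliptic equation with constant coefficients, vanishes on $T_{1/2}$, is bounded by $1$, and has zero gradient at $0$. Each limit is therefore bounded by $C|x|^2$.

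As in Step 1, we conclude that $m(\rho_1r)\leq\rho_1^{1+\sigma}m(r)$ for suitable fixed $\rho_1\in(0,\frac14)$ and $K$, and for all $r$ below a fixed threshold. Hence $m(r)\leq Cr^{1+\sigma}$. The same linear estimate now gives $|\nabla w(x)|\leq C|x|^\sigma$ near $0$. Away from $0$ this bound follows from \eqref{Lieberman}.

\smallskip\noindent\textbf{Step 3.} For a small fixed $r_0$ and a large fixed $K_0$, the function $v_0=u(r_0\,\cdot)/K_0$ belongs to $\cS_\delta$. Put $v_i=\rho^{-i(1+\sigma)}v_0(\rho^i\,\cdot)$, and let $i_0\leq\infty$ be the first index with $|\nabla v_{i_0}(0)|>\delta$. By Step 1, $v_i\in\cS_\delta$ for all finite $i\leq i_0$. If $i<i_0$ and $\rho^{i+1}/2\leq|x|\leq\rho^i/2$, then \eqref{Lieberman} applied to $v_i$ gives
\[
|\nabla v_0(x)-\nabla v_0(0)|\leq C\rho^{i\sigma}\leq C|x|^\sigma .
\]
If $i_0<\infty$ and $|x|\leq\rho^{i_0}/2$, the same bound follows from Step 2 applied to $v_{i_0}$. This proves the theorem for $|x-x_0|$ smaller than a fixed constant. The remaining case is covered by \eqref{Lieberman}.
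\end{proof}

\end{document}
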